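\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[in]{fullpage}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
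\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[The Bellows conjecture in symmetric spaces]{Periods of invariant forms and the Bellows conjecture in symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An invariant $k$-form on a symmetric space of noncompact type assigns a volume to every polyhedral $(k-1)$-cycle. The form has the \textit{Bellows property} if this volume cannot change while the faces of the cycle move rigidly. For the volume forms of Lobachevsky spaces of dimension at least~$3$, the Bellows conjecture was proved by Gaifullin in odd dimensions and by Li in even dimensions. We prove that every invariant form of odd degree $k\ge3$, on every symmetric space of noncompact type, has the Bellows property. For each even $k\ge4$ we prove that, outside a finite list of irreducible spaces, a $k$-form has this property if and only if it is decomposable. In particular, the property fails in quaternionic hyperbolic spaces of large dimension. In spaces of compact type, including spheres, we show that a suitable exponential of the volume is an algebraic function along algebraic flexions. The proofs rest on a Schl\"afli formula valid for all invariant forms.
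\end{abstract}

\maketitle

\section{Introduction}

A closed polyhedral hypersurface in a space of constant curvature is called \textit{flexible} if its shape can be changed continuously while each face moves as a rigid body. The \textit{Bellows conjecture}, posed by Connelly~\cite{Con78} for Euclidean three-space, asserts that the enclosed volume does not change during such a motion. Polygons show that the dimension must be at least~$3$.

In Euclidean spaces the conjecture is a theorem of Sabitov~\cite{Sab98} in dimension~$3$ and of Gaifullin~\cite{Gai14} in higher dimensions. In spheres it is false~\cite{Ale97}, \cite{Gai15a}, and so is a modified version that allows one to replace vertices by their antipodes~\cite{Gai25}. For the Lobachevsky space~$\Lambda^n$, Gaifullin~\cite{Gai15} proved the conjecture when $n$ is odd, by studying the monodromy of the volume of a simplex. His argument gives nothing for even~$n$. That case was settled recently by Li~\cite{Li1}, who used a cancellation specific to real hyperbolic geometry; Li also treated ideal vertices~\cite{Li2}.

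These results raise the question of what makes the volume constant, and whether parity is more than a feature of one proof. The aim of this paper is to answer this question for symmetric spaces.

Let $X$ be a Riemannian symmetric space of noncompact type, and let $G$ be the identity component of its isometry group. We denote by $\CA^*(X)$ the algebra of $G$-invariant real differential forms on~$X$. It contains the volume form, and also the K\"ahler, Chern, Pontryagin, and Borel forms when these are defined. Every $\omega\in\CA^k(X)$ is closed. Hence a polyhedral $(k-1)$-cycle $P$ in~$X$ has a well-defined \textit{$\omega$-volume} $\CV_\omega(P)$, the integral of $\omega$ over any chain bounded by~$P$. A \textit{flexion} is a continuous deformation of $P$ in which every face is moved by elements of~$G$. We say that $\omega$ has the \textit{Bellows property} if $\CV_\omega$ is constant during all flexions of all cycles. The faces may be curved or degenerate, and self-intersections are allowed. Precise definitions are given in Section~\ref{s_def}.

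\begin{theorem}\label{t_odd}
On any symmetric space of noncompact type, every invariant form of odd degree $k\ge3$ has the Bellows property.
\end{theorem}

The main theorem of~\cite{Gai15} is the case $X=\Lambda^k$. Our proof is independent of that result and does not use the monodromy of the volume of a simplex.

In even degrees the answer is different. Call an invariant form \textit{decomposable} if it is a linear combination of products $\omega_1\wedge\omega_2$ of invariant forms of positive degrees, and \textit{indecomposable} otherwise.

\begin{theorem}\label{t_even}
Let $k\ge4$ be even.
\begin{enumerate}
\item On any symmetric space of noncompact type, every decomposable invariant $k$-form has the Bellows property.
\item There is a finite list of irreducible symmetric spaces of noncompact type, depending on~$k$, such that on any irreducible space outside this list no indecomposable invariant $k$-form has the Bellows property.
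\end{enumerate}
\end{theorem}

Thus parity does govern the problem. The volume form of $\Lambda^k$ is indecomposable, so Li's theorem describes one of finitely many possible exceptions in each even degree.

\begin{cor}\label{c_list}
All invariant forms of degree at least~$3$ have the Bellows property on each of the following spaces and on their products: odd-dimensional Lobachevsky spaces, complex hyperbolic spaces, symmetric spaces of complex semisimple groups, $SL_{2m+1}(\R)/SO(2m+1)$, $SL_m(\HH)/Sp(m)$, and $E_{6(-26)}/F_4$. On a quaternionic hyperbolic space of sufficiently large dimension, the invariant $4$-form does not have this property, while all its higher powers do.
\end{cor}

In spaces of compact type the volume may vary, but our method shows how it varies. We call a flexion \textit{algebraic} if the isometries moving the faces are real analytic algebraic functions of the parameter. Any two positions of a flexion can be joined by finitely many algebraic flexions.

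\begin{theorem}\label{t_compact}
Let $X$ be a symmetric space of compact type, and let $\omega$ be an invariant $k$-form with integer periods, $k\ge2$. Let $P_t$ be an algebraic flexion of a polyhedral $(k-1)$-cycle, and let $\CV(t)$ be the integral of $\omega$ over the chain swept out between the times $t_0$ and~$t$. Then $\exp(2\pi i\,\CV(t))$ is an algebraic function of~$t$.
\end{theorem}

In particular, if $V(t)$ is the generalized oriented volume of a polyhedron in~$\bS^n$ during an algebraic flexion, then $\exp\bigl(2\pi iV(t)/\vol\bS^n\bigr)$ is algebraic in~$t$.

The outline of the proof of Theorem~\ref{t_odd} is taken from~\cite{Gai15}: complexify the configuration space, show that the periods of the differential of the volume are both real and purely imaginary, and conclude that this differential vanishes. We obtain the two constraints differently. The periods are real because of a Schl\"afli formula, in which dihedral angles are replaced by characters of the compact stabilizers of the faces of codimension one in the cycle. They belong to $i^k\R$ because they are periods of $\omega$ on the complexification of~$X$, which retracts onto the compact dual space. For Theorem~\ref{t_even}(2) we realize a family of locally gauge equivalent lattice connections by a flexible polyhedron.

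Several ingredients have well-known relatives. Our Schl\"afli formula is a piecewise analogue of the variation formula for Cheeger--Simons classes~\cite{ChSi85}; for another generalization of the classical formula see~\cite{RiSc99}. The moment maps we use come from equivariant Chern--Weil theory~\cite{BeVe82}. The passage to the compact dual is standard in the theory of flat bundles~\cite{Dup78}. The construction in Section~\ref{s_ex} is a discrete analogue of the realization of connections by maps to Grassmannians~\cite{NaRa61}.

\begin{remark}
The even case is not settled completely. We do not determine the finite list in Theorem~\ref{t_even}(2); for instance, we do not know the answer for the $4$-form on the quaternionic hyperbolic plane. Nor do we address whether a flexible polyhedron in~$\Lambda^n$ stays scissors congruent to itself, which is the hyperbolic case of the Strong Bellows conjecture; see~\cite{GaIg18}.
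\end{remark}

The paper is organized as follows. Section~\ref{s_forms} collects facts on invariant forms, and Section~\ref{s_def} introduces flexions and their configuration spaces. Section~\ref{s_cont} contains Schl\"afli's formula and the two constraints on periods. Theorems~\ref{t_odd}, \ref{t_even}(1), and~\ref{t_compact} are proved in Section~\ref{s_proofs}. Flexions with non-constant volume are constructed in Section~\ref{s_ex}, and Section~\ref{s_class} completes the proofs of Theorem~\ref{t_even} and Corollary~\ref{c_list}.

Throughout, an element of a Lie algebra acting on a manifold and the vector field it generates are denoted by the same letter. Real linear functionals on a Lie algebra are extended to its complexification by $\C$-linearity.

\section{Invariant forms on symmetric spaces}\label{s_forms}

In this section $X=G/H$ is of noncompact or of compact type, and we put $\varepsilon=-1$ or $\varepsilon=1$, respectively. Here $G$ is the identity component of the isometry group, $H$ is the stabilizer of a point, and $\fg=\fh\oplus\fp$ is the corresponding decomposition. We have $\CA^k(X)=(\bigwedge^k\fp^*)^H$, and all invariant forms are parallel and closed. For these and other standard facts on symmetric spaces see~\cite{Hel78}.

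\begin{lem}\label{l_moment}
For every $\omega\in\CA^k(X)$, $k\ge2$, there is a linear map $\mu$ from $\fg$ to the space of $(k-2)$-forms on $X$ such that
\begin{equation}\label{e_moment}
d\mu(\xi)=\iota_\xi\omega,\qquad g^*\mu(\Ad_g\xi)=\mu(\xi)\qquad(\xi\in\fg,\ g\in G).
\end{equation}
\end{lem}

\begin{proof}
Replace the metric by the invariant metric $\varepsilon\Ric$, which has the same Levi-Civita connection. Now the Ricci operator is $\varepsilon$ times the identity. Let $\Delta=d\delta+\delta d$ be the Hodge Laplacian. A Killing field satisfies $\nabla^*\nabla\xi=\Ric\xi$, so Bochner's formula gives $\Delta\xi^\flat=2\varepsilon\xi^\flat$.

The bundle map $v^\flat\mapsto\iota_v\omega$ is parallel. It therefore commutes with $\nabla^*\nabla$ and with the action of the holonomy algebra, and hence with~$\Delta$ by the Weitzenb\"ock formula. Thus $\Delta\iota_\xi\omega=2\varepsilon\,\iota_\xi\omega$. Also $d\iota_\xi\omega=0$, since $\omega$ is closed and invariant. So we may take $\mu(\xi)=\frac{\varepsilon}{2}\,\delta\iota_\xi\omega$.
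\end{proof}

Realize $G$ as a group of real matrices, using the adjoint representation when $\varepsilon=-1$. Then $G$ is the identity component of a real algebraic group. For $L=G$, and for any compact subgroup $L\subset G$, let $L_\C$ be the Zariski closure of $L$ in the group of invertible complex matrices. Recall that a compact matrix group $L$ is real algebraic, that it is a maximal compact subgroup of~$L_\C$, and that the characters of its identity component $L^0$ extend to algebraic characters of~$L_\C^0$.

Put $X_\C=G_\C/H_\C$. There is a natural equivariant map $X\to X_\C$. An element $\omega\in(\bigwedge^k\fp^*)^H$ extends to an $H_\C$-invariant complex multilinear form on $\fp\otimes\C$. This defines a $G_\C$-invariant holomorphic form $\omega_\C$ on $X_\C$ whose pullback to $X$ is~$\omega$. The form $\omega_\C$ is closed, because $d\omega_\C$ is invariant and vanishes on~$\fp$.

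\begin{lem}\label{l_periods}
If $X$ is of noncompact type, then all periods of $\omega_\C$ belong to $i^k\R$. If $X$ is of compact type, then $\omega_\C$ and $\omega$ have the same periods.
\end{lem}

\begin{proof}
Let $U\subset G_\C$ be the maximal compact subgroup with Lie algebra $\fh\oplus i\fp$ in the first case, and let $U=G$ in the second. The inclusions $U\subset G_\C$ and $H\subset H_\C$ are homotopy equivalences. Hence so is the map $U/H\to X_\C$, and every cycle in $X_\C$ is homologous to a cycle in~$U/H$. This proves the second assertion. In the first case the tangent space of $U/H$ at the base point is~$i\fp$, on which $\omega_\C$ takes values in~$i^k\R$. By $U$-invariance the same holds at every point of~$U/H$.
\end{proof}

For $X$ of noncompact type, $X_u=U/H$ is its compact dual, and $\omega\mapsto i^{-k}\omega_\C|_{X_u}$ is an isomorphism of algebras $\CA^*(X)\cong H^*(X_u;\R)$.

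The next lemma is where compactness of stabilizers is used.

\begin{lem}\label{l_char}
Let $L\subset G$ be a compact subgroup, and let $\psi\colon\fg\to\R$ be an $\Ad(L)$-invariant linear functional. Let $\Gamma$ be a smooth connected affine complex curve, and let $h\colon\Gamma\to L_\C$ be a regular map. Then
\begin{equation}\label{e_log}
\psi(h^{-1}dh)=\sum_a c_a\,\frac{df_a}{i f_a},
\end{equation}
where the $c_a$ are real numbers and the $f_a$ are nowhere vanishing regular functions on~$\Gamma$.
\end{lem}

\begin{proof}
Multiplying $h$ on the left by a constant does not change $h^{-1}dh$, so we may assume that $h$ takes values in~$L_\C^0$. Let $\fl$ be the Lie algebra of~$L$. By invariance, $\psi$ vanishes on $[\fl,\fl]$. The quotient $L^0/[L^0,L^0]$ is a compact torus. If $\chi_a$ is a basis of its character group, then the real functionals $d\chi_a/i$ form a basis of $(\fl/[\fl,\fl])^*$. Write $\psi|_\fl=\sum c_a\,d\chi_a/i$ and take $f_a=\chi_a\circ h$.
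\end{proof}

\section{Flexible polyhedra and their volumes}\label{s_def}

Let $K$ be a finite simplicial complex of dimension $k-1$, where $k\ge2$, and let $z=\sum z_\sigma\sigma$ be an integral simplicial $(k-1)$-cycle in~$K$. The letters $\sigma$ and $F$ will denote oriented simplices of dimensions $k-1$ and $k-2$, and $[\sigma:F]$ is their incidence number. The letter $\rho$ will denote a simplex of any dimension. Since $z$ is a cycle,
\begin{equation}\label{e_cycle}
\sum_\sigma z_\sigma[\sigma:F]=0\quad\text{for every }F.
\end{equation}
A \textit{form on}~$K$ is a collection of smooth forms on its simplices that agree under restriction to faces. By Stokes' theorem, the differential of such a form integrates to zero over~$z$.

\begin{defin}
A \textit{polyhedron} of type $(K,z)$ in $X$ is a continuous map $P\colon K\to X$ that is smooth on each closed simplex. A \textit{flexion} of $P$ is a continuous family $P_t$ of polyhedra, starting at~$P$, such that for every $t$ and $\rho$ we have $P_t|_\rho=g\circ P|_\rho$ for some $g\in G$.
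\end{defin}

If $X$ is of noncompact type, it is diffeomorphic to a Euclidean space. So any $\omega\in\CA^k(X)$ equals $d\beta$ for some form~$\beta$, and we put
$$
\CV_\omega(P)=\int_zP^*\beta .
$$
This number does not depend on~$\beta$.

\begin{example}
Let $X=\Lambda^k$, and let $\omega$ be the volume form. Consider a family of polyhedra with geodesic faces and constant edge lengths, parametrized pseudo-linearly as in~\cite[Sect.~7]{Gai15}. The vertices of a simplex have a constant Gram matrix and span a proper non-degenerate subspace of~$\R^{1,k}$. Hence all positions of this simplex differ by elements of~$G$. So the family is a flexion in our sense, and $\CV_\omega$ is its generalized oriented volume.
\end{example}

\begin{example}\label{ex_bary}
In any $X$ of noncompact type, a choice of points $o_u$ for the vertices $u$ of $K$ determines a \textit{barycentric polyhedron}. The point with barycentric coordinates $\lambda_u$ is sent to the unique minimum of the function $\sum\lambda_u\operatorname{dist}^2(\cdot,o_u)$; see~\cite{Kar77}. This function has positive definite Hessian, so the minimum depends smoothly on the $\lambda_u$ and the~$o_u$. The construction commutes with isometries. Each face lies in every complete totally geodesic submanifold that contains its vertices.
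\end{example}

Fix a polyhedron~$P$ in a space of either type. Let $H_\rho\subset G$ be the pointwise stabilizer of~$P(\rho)$; it is compact. Define the \textit{configuration space} and its complex counterpart by
\begin{align*}
\CC&=\bigl\{(g_\rho)\in\textstyle\prod_\rho G\ :\ g_{\rho}^{-1}g_{\rho'}\in H_\rho\text{ whenever }\rho\subset\rho'\bigr\},\\
\CC_\C&=\bigl\{(g_\rho)\in\textstyle\prod_\rho G_\C\ :\ g_{\rho}^{-1}g_{\rho'}\in (H_\rho)_\C\text{ whenever }\rho\subset\rho'\bigr\}.
\end{align*}
The set $\CC$ is semialgebraic, and $\CC_\C$ is an affine variety containing it.

A point $g\in\CC$ defines a polyhedron $P^g$, equal to $g_\rho\circ P$ on each~$\rho$. Stabilizers of points of $X_\C$ are Zariski closed, so $(H_\rho)_\C$ fixes the image of $\rho$ in $X_\C$ pointwise. Hence the same formula defines a continuous map $P^g\colon K\to X_\C$ for every $g\in\CC_\C$.

\begin{lem}\label{l_lift}
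Every flexion of $P$ has the form $P^{g(t)}$ for a continuous path $g(t)$ in~$\CC$.
\end{lem}

\begin{proof}
Closed subgroups of a compact Lie group satisfy the descending chain condition. So $H_\rho$ is the stabilizer of a finite tuple of points $P(y_1),\dots,P(y_m)$ with $y_j\in\rho$. The action of $G$ on $X^m$ is proper, so the orbit of this tuple is homeomorphic to $G/H_\rho$. Thus $(P_t(y_1),\dots,P_t(y_m))$ is a continuous path in $G/H_\rho$. Lift it to a path $g_\rho(t)$ in~$G$; then $P_t|_\rho=g_\rho(t)\circ P|_\rho$. If $\rho\subset\rho'$, then $g_\rho(t)$ and $g_{\rho'}(t)$ agree on $P(\rho)$, so $g(t)\in\CC$.
\end{proof}

A \textit{Nash arc} is a real analytic map from an open interval to $\CC$ whose matrix entries are algebraic functions. The algebraic flexions of the Introduction are the families $P^{g(t)}$ given by Nash arcs. Any two points in a connected component of a semialgebraic set are joined by a continuous semialgebraic path, and such a path is a Nash arc on each interval of some finite partition~\cite[Ch.~2]{BCR98}. The function $g\mapsto\CV_\omega(P^g)$ is continuous on~$\CC$. Hence:

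\begin{lem}\label{l_nash}
To prove the Bellows property it suffices to show that $\CV_\omega(P^g)$ is constant along every Nash arc in~$\CC$, for every~$P$.\qed
\end{lem}

Finally, we compute the derivative of the volume. Suppose that $P_t|_\sigma=g_\sigma(t)\circ P|_\sigma$ with $g_\sigma(t)$ smooth, and put $\Phi(t,y)=P_t(y)$. By Stokes' theorem, the increment of $\CV_\omega(P_t)$ over $[a,b]$ is the integral of $\Phi^*\omega$ over $[a,b]\times z$. In the compact case we take this integral as the definition of the increment. By invariance of~$\omega$,
\begin{equation}\label{e_pull}
\Phi^*\omega=dt\wedge P^*\iota_{\xi_\sigma}\omega\quad\text{on }[a,b]\times\sigma,\qquad \xi_\sigma=g_\sigma^{-1}\dot g_\sigma .
\end{equation}
Therefore, with $\eta_\sigma=\dot g_\sigma g_\sigma^{-1}$,
\begin{equation}\label{e_var}
\frac{d}{dt}\CV_\omega(P_t)=\sum_\sigma z_\sigma\int_\sigma P^*\iota_{\xi_\sigma}\omega=\sum_\sigma z_\sigma\int_\sigma P_t^*\iota_{\eta_\sigma}\omega .
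\end{equation}

\section{Schl\"afli's formula and the analytic continuation of volume}\label{s_cont}

Fix $P$ and $\omega$, and take $\mu$ from Lemma~\ref{l_moment}. Define real linear functionals on $\fg$ by
$$
\varphi_\sigma(\xi)=\int_\sigma P^*\iota_\xi\omega,\qquad \psi_F(\xi)=\int_FP^*\mu(\xi).
$$
Let $\Gamma$ be a smooth connected affine complex curve, and let $g\colon\Gamma\to\CC_\C$ be a regular map. Consider the regular $1$-form
\begin{equation}\label{e_theta}
\theta=\sum_\sigma z_\sigma\,\varphi_\sigma(g_\sigma^{-1}dg_\sigma)
\end{equation}
on~$\Gamma$. By~\eqref{e_var}, its restriction to a real path mapped into $\CC$ is the differential of the volume. So $\int\theta$ is the analytic continuation of the volume to~$\Gamma$.

\begin{propos}[Schl\"afli's formula]\label{p_schl}
For $F\subset\sigma$, put $h_{F\sigma}=g_F^{-1}g_\sigma\colon\Gamma\to(H_F)_\C$. Then
\begin{equation}\label{e_schl}
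\theta=\sum_{F\subset\sigma}z_\sigma[\sigma:F]\,\psi_F(h_{F\sigma}^{-1}dh_{F\sigma}).
\end{equation}
Consequently, all periods of $\theta$ are real, and $\theta$ has at most simple poles on the smooth projective completion of~$\Gamma$.
\end{propos}

\begin{proof}
Stokes' theorem and the first identity in~\eqref{e_moment} give $\varphi_\sigma=\sum_F[\sigma:F]\psi_F$. If $h\in H_F$, then $h\circ P=P$ on~$F$, so the second identity gives
$$
\psi_F(\Ad_h\xi)=\int_FP^*h^*\mu(\Ad_h\xi)=\psi_F(\xi).
$$
This is a Zariski closed condition on~$h$, so it holds for all $h\in(H_F)_\C$. From $g_\sigma=g_Fh_{F\sigma}$ we obtain
$$
g_\sigma^{-1}dg_\sigma=\Ad_{h_{F\sigma}}^{-1}(g_F^{-1}dg_F)+h_{F\sigma}^{-1}dh_{F\sigma},
$$
and hence
$$
\psi_F(g_\sigma^{-1}dg_\sigma)=\psi_F(g_F^{-1}dg_F)+\psi_F(h_{F\sigma}^{-1}dh_{F\sigma}).
$$
Multiply by $z_\sigma[\sigma:F]$ and sum. The first terms cancel by~\eqref{e_cycle}, which proves~\eqref{e_schl}.

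By Lemma~\ref{l_char}, $\theta$ is now a real linear combination of forms $df/(if)$, where $f$ is a nowhere vanishing regular function. Each such form has at most simple poles, and its periods lie in~$2\pi\Z$.
\end{proof}

For a non-degenerate geodesic face $F$ in $\Lambda^k$, the group $H_F^0$ consists of the rotations about~$F$. On the generator of these rotations, $\psi_F$ takes the value $\pm\vol(F)/(k-1)$. In this case~\eqref{e_schl} is the classical formula of Schl\"afli for a deformation with rigid faces.

\begin{propos}\label{p_per}
Every period of $\theta$ is a period of $\omega_\C$ on~$X_\C$.
\end{propos}

\begin{proof}
Let $c\colon S^1\to\Gamma$ be a smooth loop. Define a continuous map $\Phi\colon S^1\times K\to X_\C$ by $\Phi(t,y)=P^{g(c(t))}(y)$. It is smooth on each $S^1\times\sigma$. The form $\omega_\C$ is $G_\C$-invariant, so~\eqref{e_pull} holds for it, now with $\xi_\sigma\in\fg\otimes\C$. Since $\omega_\C$ is holomorphic, $\iota_\xi\omega_\C$ depends $\C$-linearly on~$\xi$. Thus
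$$
\int_c\theta=\int_{S^1\times z}\Phi^*\omega_\C ,
$$
and $S^1\times z$ is a cycle.
\end{proof}

It remains to attach a curve to a Nash arc $g(t)$. Let $\Gamma_0$ be the Zariski closure of its graph in $\C\times\CC_\C$. It is irreducible, because analytic functions on an interval form an integral domain. It has dimension one, because the entries of $g(t)$ are algebraic over~$\C(t)$. Let $\Gamma$ be the smooth part of~$\Gamma_0$, with its projection to~$\CC_\C$. For all but finitely many~$t$, the point $(t,g(t))$ lies in~$\Gamma$. The pullback of $\theta$ along this path is the differential of the volume. We call $\Gamma$ the \textit{curve of the arc}.

\section{Proofs of Theorems~\ref{t_odd}, \ref{t_even}(1), and~\ref{t_compact}}\label{s_proofs}

\begin{proof}[Proof of Theorem~\ref{t_odd}]
Let $\Gamma$ be the curve of a Nash arc. The periods of $\theta$ are real by Proposition~\ref{p_schl}. They belong to $i^k\R=i\R$ by Proposition~\ref{p_per} and Lemma~\ref{l_periods}. So they all vanish.

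In particular, the residues of $\theta$ vanish. Since its poles are at most simple, $\theta$ is holomorphic on the projective completion of~$\Gamma$. Having no periods, it is the differential of a holomorphic function on a compact curve. Hence $\theta=0$, and the volume is constant along the arc. Now apply Lemma~\ref{l_nash}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_even}(1)]
By linearity we may assume that $\omega=\omega_1\wedge\omega_2$, where $\omega_j=d\beta_j$ are invariant forms of positive degrees. By Lemma~\ref{l_nash}, it is enough to consider a smooth path in~$\CC$. Fix~$t$, and on each simplex $\rho$ put
$$
\alpha_j=P_t^*\iota_{\eta_\rho}\omega_j,\qquad \eta_\rho=\dot g_\rho g_\rho^{-1}.
$$
For $y\in\rho$, the value of the field $\eta_\rho$ at $P_t(y)$ is the velocity $\partial_tP_t(y)$, which does not depend on~$\rho$. So $\alpha_1$ and $\alpha_2$ are forms on~$K$. They are closed, since $d\iota_\eta\omega_j=0$ for all $\eta\in\fg$. By~\eqref{e_var},
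$$
\frac{d}{dt}\CV_\omega(P_t)=\int_z\alpha_1\wedge dP_t^*\beta_2\pm\int_z dP_t^*\beta_1\wedge\alpha_2 .
$$
Both integrands are differentials of forms on~$K$, so both integrals vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_compact}]
Let $\Gamma$ be the curve of the arc. By Proposition~\ref{p_per} and Lemma~\ref{l_periods}, the periods of $\theta$ are integers. Hence $f=\exp(2\pi i\int\theta)$ is a single-valued holomorphic function on~$\Gamma$. At each puncture, $2\pi i\theta$ has at most a simple pole by Proposition~\ref{p_schl}, and its residue is an integer. So $f$ is meromorphic on the projective completion of~$\Gamma$, and is therefore algebraic over~$\C(t)$. On a subinterval of the arc, $\exp(2\pi i\,\CV(t))$ is a constant multiple of~$f$. The resulting polynomial relation holds on the whole arc, since $\CV(t)$ is real analytic.
\end{proof}

\section{Flexible polyhedra with non-constant volumes}\label{s_ex}

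Let $\F$ be $\R$, $\C$, or the quaternions~$\HH$. Endow the right vector space of columns $\F^{p+q}$ with the Hermitian form $x^*Jy$, where $J=\operatorname{diag}(1_p,-1_q)$. Let $X_{p,q}=X_{p,q}(\F)$ be the symmetric space of positive definite $p$-dimensional subspaces. It is acted on by the identity component $\widetilde G$ of $U(p,q;\F)$, whose Lie algebra we denote by~$\widetilde\fg$.

A \textit{frame} is a $(p+q)\times p$ matrix $x$ with $x^*Jx=1_p$. If $\F=\R$, we also require its upper $p\times p$ block to have positive determinant. The frames form a principal bundle $\CE\to X_{p,q}$ with structure group $L=SO(p)$, $U(p)$, or $Sp(p)$. Each point of $X_{p,q}$ has a unique frame whose upper block is Hermitian and positive definite. We call it the \textit{canonical frame}.

The bundle $\CE$ carries the invariant connection $A=x^*J\,dx$. Let $\Omega$ be its curvature. An $\Ad$-invariant homogeneous polynomial $Q$ of degree $j$ on the Lie algebra $\fl$ of~$L$, regarded as a symmetric $j$-linear form, defines the form
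$$
\omega_Q=Q(\Omega,\dots,\Omega)\in\CA^{2j}(X_{p,q}).
$$
We call $Q$ \textit{indecomposable} if it is not a polynomial in invariants of smaller degrees.

\begin{propos}\label{p_ex}
Let $k=2j\ge4$, and fix $\F$ and~$p$. There is $q_0$ such that, for every $q\ge q_0$ and every indecomposable $Q$ of degree~$j$, the form $\omega_Q$ on $X_{p,q}$ does not have the Bellows property.
\end{propos}

We first fix $Q$ and construct a flexion for one value of~$q$. Two lemmas are needed. For $\xi\in\widetilde\fg$, the function $m(\xi)=\iota_\xi A=x^*J\xi x$ on $\CE$ is a section of the adjoint bundle.

\begin{lem}\label{l_cw}
We have $d_Am(\xi)=-\iota_\xi\Omega$. Hence the form $\mu_Q(\xi)=-jQ(m(\xi),\Omega,\dots,\Omega)$ satisfies $d\mu_Q(\xi)=\iota_\xi\omega_Q$.
\end{lem}

\begin{proof}
Invariance of $A$ gives $\iota_\xi dA=-dm(\xi)$. Contracting $\Omega=dA+\frac12[A,A]$ with $\xi$ gives the first formula. The second follows from it and the Bianchi identity.
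\end{proof}

Let $T\subset L$ be a maximal torus with Lie algebra~$\ft$. For regular $\xi_0\in\ft$, the orbit $O=\Ad(L)\xi_0$ is the base of the principal $T$-bundle $L\to O$, $b\mapsto\Ad_b\xi_0$. Let $\kappa\in H^{k-2}(O;\R)$ be the characteristic class of this bundle given by the polynomial $y\mapsto Q(\xi_0,y,\dots,y)$ on~$\ft$.

\begin{lem}\label{l_kappa}
The regular element $\xi_0$ can be chosen so that $\kappa\ne0$.
\end{lem}

\begin{proof}
By Borel's theorem~\cite{Bor53}, the kernel of the Chern--Weil map $\R[\ft]\to H^*(L/T;\R)$ is the ideal $I$ generated by the Weyl invariants of positive degree. Since $Q$ is indecomposable, $Q|_\ft$ can be included in a system of basic invariants. The Jacobian of such a system is a nonzero multiple of the product of the positive roots~\cite[Sect.~3.13]{Hum90}. That product represents a nonzero multiple of the Euler class of $L/T$, so it is not in~$I$. Therefore not all partial derivatives of $Q|_\ft$ lie in~$I$. The vectors $\xi\in\ft$ with $\partial_\xi Q|_\ft\in I$ form a proper subspace, and we take a regular $\xi_0$ outside it.
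\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_ex}]
\textsl{Step 1: the complex.}
Let $\Sigma$ be the $(k-2)$-skeleton of a triangulation of~$O$, and let $f\colon\Sigma\to O$ be the inclusion. Choose an integral $(k-2)$-cycle $w$ in $\Sigma$ with $\langle f^*\kappa,w\rangle\ne0$.

Replace $\Sigma$ by its $r$-fold edgewise subdivision~\cite{EdGr00}. As $r\to\infty$, the mesh tends to zero, while the number of neighbors of a vertex stays bounded by some~$d$. For a vertex $v$ put $\xi_v=f(v)\in O\subset\fl$. For adjacent vertices choose $a_{vv'}\in L$ such that
\begin{equation}\label{e_a}
a_{vv'}\xi_{v'}=\xi_va_{vv'},\qquad a_{v'v}=a_{vv'}^{-1},
\end{equation}
and put $a_{vv}=1$. By compactness of~$O$, these can be chosen so that $\max\|a_{vv'}-1\|\to0$ as $r\to\infty$. We take $r$ large.

Regard $S^1$ as the boundary of a triangle with vertices $0,1,2$. Let $K$ be a product triangulation of $\Sigma\times S^1$ with no new vertices, and let $z=w\times[S^1]$. For vertices $u=(v,i)$ and $u'=(v',i')$ of a common simplex, put $\xi_u=\xi_v$ and $a_{uu'}=a_{vv'}$. We call $i$ the \textit{level} of~$u$. Each vertex of $K$ has at most $3d+2$ neighbors.

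Every $(k-1)$-simplex $\sigma$ lies in exactly one of the three layers $\Sigma\times[i,i+1]$, $i\in\Z/3$. For $u\in\sigma$, put $\tau^\sigma_u=1$ if $\sigma$ lies in $\Sigma\times[2,0]$ and $u$ has level~$0$, and $\tau_u^\sigma=0$ otherwise. For an edge $uu'$, the difference $n_{uu'}=\tau^\sigma_u-\tau^\sigma_{u'}$ does not depend on the simplex $\sigma$ containing it. Define
\begin{equation}\label{e_gauge}
a_{uu'}(s)=e^{sn_{uu'}\xi_u}a_{uu'}=e^{s\tau_u^\sigma\xi_u}\,a_{uu'}\,e^{-s\tau_{u'}^\sigma\xi_{u'}} .
\end{equation}
The second equality follows from~\eqref{e_a}. It shows that $a_{u'u}(s)=a_{uu'}(s)^*$.

\smallskip
\textsl{Step 2: the flexion.}
Let $N$ be the number of vertices of~$K$, and put $q=pN$. Let $Y(s)$ be the Hermitian $q\times q$ matrix with $p\times p$ blocks
$$
Y_{uu}=1_p,\qquad Y_{uu'}=2\bigl(1_p-a_{uu'}(s)\bigr)\ \text{ for adjacent }u,u',
$$
and with all other blocks zero. For large $r$ and small~$|s|$,
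$$
\|Y(s)-1\|\le2(3d+2)\max\|a_{uu'}(s)-1\|<1,
$$
so $Y(s)$ is positive definite. Let $y_u(s)$ be the block columns of $Y(s)^{1/2}$, and put
$$
x_u(s)=\begin{pmatrix}\sqrt2\cdot1_p\\ y_u(s)\end{pmatrix}.
$$
Then $x_u^*Jx_{u'}=2\cdot 1_p-Y_{uu'}$. So each $x_u(s)$ is a canonical frame, and $x_u^*Jx_{u'}=2a_{uu'}(s)$ for adjacent vertices. The columns of all the $x_u(s)$ are linearly independent. Let $P_s$ be the barycentric polyhedron whose vertices are the subspaces spanned by these frames.

Fix~$\sigma$. By~\eqref{e_gauge}, the frames $x_u(s)e^{s\tau^\sigma_u\xi_u}$, $u\in\sigma$, have a Gram matrix independent of~$s$. Their span contains a maximal positive subspace and is therefore non-degenerate. By Witt's theorem these tuples of frames lie in one orbit of $U(p,q;\F)$. Lifting the path gives a smooth family $g_\sigma(s)\in\widetilde G$ with $g_\sigma(0)=1$ and
$$
g_\sigma(s)\,x_u(0)=x_u(s)\,e^{s\tau_u^\sigma\xi_u}\qquad(u\in\sigma).
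$$
Right multiplication does not change the subspace spanned by a frame. Hence $P_s|_\sigma=g_\sigma(s)\circ P_0|_\sigma$, and $P_s$ is a flexion. Writing $x_u=x_u(0)$ and $\eta_\sigma=\dot g_\sigma(0)$, we have
\begin{equation}\label{e_eta}
\eta_\sigma x_u=\dot x_u(0)+\tau_u^\sigma\,x_u\xi_u .
\end{equation}

\smallskip
\textsl{Step 3: the derivative of the volume.}
By~\eqref{e_var}, Lemma~\ref{l_cw}, and Stokes' theorem,
\begin{equation}\label{e_der}
D:=\frac{d}{ds}\Big|_{s=0}\CV_{\omega_Q}(P_s)=\sum_{F\subset\sigma}z_\sigma[\sigma:F]\int_FP_0^*\mu_Q(\eta_\sigma).
\end{equation}
For a simplex $\rho$, let $W_\rho$ be the span of the columns of the $x_u$, $u\in\rho$. The positive $p$-planes in $W_\rho$ form a complete totally geodesic submanifold, which contains $P_0(\rho)$ by Example~\ref{ex_bary}. So the integral in~\eqref{e_der} depends only on the restriction of $\eta_\sigma$ to~$W_F$.

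Define $\zeta_F$ by $\zeta_Fx_u=x_u\xi_u$ for $u\in F$, and $\zeta_F=0$ on $W_F^\perp$. By~\eqref{e_a} this operator is skew-Hermitian, so $\zeta_F\in\widetilde\fg$.

If $F\not\subset\Sigma\times\{0\}$, then the numbers $\tau_u^\sigma$, $u\in F$, are the same for all $\sigma\supset F$. By~\eqref{e_eta} and~\eqref{e_cycle}, such an $F$ contributes nothing to~\eqref{e_der}. Suppose that $F\subset\Sigma\times\{0\}$. Then $\eta_\sigma|_{W_F}$ is the sum of a part independent of $\sigma$ and a part that equals $\zeta_F|_{W_F}$ for $\sigma$ in the layer $\Sigma\times[2,0]$ and zero for all other~$\sigma$. The sum of $z_\sigma[\sigma:F]$ over this layer is the coefficient of $F$ in $\partial(w\times[2,0])$. It equals the coefficient $w_F$ of $F$ in~$w$, up to a sign independent of~$F$. Identifying $\Sigma\times\{0\}$ with~$\Sigma$, we obtain
\begin{equation}\label{e_der2}
D=\pm j\sum_Fw_F\int_FP_0^*\,Q(m(\zeta_F),\Omega,\dots,\Omega).
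\end{equation}

The operators $\zeta_F$ and $\zeta_{F'}$ agree on $W_{F\cap F'}$. So the sections $m(\zeta_F)$ fit together into one section $\hat\xi$ of the adjoint bundle of $P_0^*\CE$ over~$\Sigma$. The flow of $\zeta_F$ fixes the vertices of $P_0(F)$, and hence fixes $P_0(F)$ pointwise. By Lemma~\ref{l_cw}, $\hat\xi$ is therefore parallel on every simplex. In the frame $x_u$ its value is~$\xi_u$. Thus, in the canonical frames, $\hat\xi$ is a map $\hat f\colon\Sigma\to O$ that agrees with $f$ at the vertices.

The frames in which $\hat\xi=\xi_0$ form a principal $T$-subbundle of $P_0^*\CE$, isomorphic to the pullback of $L\to O$ by~$\hat f$. Since $\hat\xi$ is parallel, the connection reduces to this subbundle. The integrand in~\eqref{e_der2} is then its Chern--Weil form for the polynomial $Q(\xi_0,y,\dots,y)$. This form differs from the Chern--Weil form of a connection pulled back from $O$ by the differential of a form on~$\Sigma$. Hence
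$$
D=\pm j\,\langle\hat f^*\kappa,w\rangle .
$$

\smallskip
\textsl{Step 4: $\hat f$ is homotopic to~$f$.}
The data $(a_{uu'},\xi_u)_{u,u'\in F}$ determine the matrices $y_u(0)$, $u\in F$, up to the action of $U(q;\F)$. This action preserves canonical frames. So $\hat f|_F$ can be computed in the fixed space $X_{p,p(k-1)}$, and it is a continuous function of these data that does not depend on~$r$.

Suppose that all $a_{uu'}=1$ and all $\xi_u$ equal one element $\xi\in O$. Then we may take for the $y_u$ the standard block columns of the identity matrix. Let $b\in L$ act on $\F^p\oplus(\F^p)^{k-1}$ by the block diagonal matrix $\tilde b=\operatorname{diag}(b,\dots,b)$. We have $\tilde bx_u=x_ub$. So $\tilde b$ fixes the barycentric simplex pointwise, and $\zeta_F$ agrees on $W_F$ with the infinitesimal action of~$\xi$. If $x$ is the canonical frame at a point of this simplex, then so is $\tilde bxb^{-1}$, whence $\tilde bx=xb$. Differentiating gives $m(\zeta_F)=\xi$ at~$x$. Thus $\hat f|_F$ is the constant map~$\xi$.

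As $r\to\infty$, the data of all simplices $F$ approach, uniformly, this compact family of constant data. Hence the distance between $\hat f$ and $f$ tends to zero uniformly on~$\Sigma$. For large $r$ the two maps are homotopic, and $D=\pm j\langle f^*\kappa,w\rangle\ne0$.

\smallskip
\textsl{Step 5: uniformity.}
For $q'\ge q$, the inclusion $X_{p,q}\subset X_{p,q'}$ takes flexions to flexions and is compatible with the forms~$\omega_Q$. For a fixed flexion, $D$ is linear in~$Q$, and it vanishes on decomposable $Q$ by Theorem~\ref{t_even}(1). So the condition $D\ne0$ defines an open subset of the projectivized space of invariants of degree $j$ modulo decomposable ones. This space is compact. Therefore finitely many of the flexions constructed above serve for all indecomposable~$Q$, and we take for $q_0$ the largest of their values of~$q$.
\end{proof}

\section{Proofs of Theorem~\ref{t_even}(2) and Corollary~\ref{c_list}}\label{s_class}

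We use the isomorphism $\CA^*(X)\cong H^*(X_u;\R)$ and the known real cohomology rings of compact symmetric spaces; see~\cite{Bor53} and \cite[Ch.~XI]{GHV76}. We also use the following observation. Let $X'\subset X$ be a totally geodesic orbit of a connected reductive subgroup of~$G$. A flexion in $X'$ by elements of this subgroup is a flexion in~$X$. So if $\omega|_{X'}$ has non-constant volume on such a flexion, then $\omega$ does not have the Bellows property.

\begin{proof}[Proof of Theorem~\ref{t_even}(2)]
Let $k=2j$. By Cartan's classification, all but finitely many irreducible spaces of noncompact type belong to the following three groups.

\smallskip
\textsl{Case 1: the spaces $SL_n(\R)/SO(n)$, $SL_n(\HH)/Sp(n)$, and the symmetric spaces of complex simple groups.}
The algebra $\CA^*(X)$ is generated by forms of odd degrees, together with one form of degree $n$ for $SL_n(\R)/SO(n)$ with $n$ even. So indecomposable $k$-forms occur only on $SL_k(\R)/SO(k)$, which we put in the list.

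\smallskip
\textsl{Case 2: the spaces $X_{p,q}(\F)$ with $p\le q$.}
Up to a finite covering, the compact dual is the quotient by $L$ of the Stiefel manifold of $p$-frames in~$\F^{p+q}$. This manifold is $(q-1)$-connected. So for $q>k$, every invariant $k$-form is $\omega_Q$ for some~$Q$. If the form is indecomposable, then so is~$Q$.

Take $q_1>k$ so large that Proposition~\ref{p_ex} applies for $q\ge q_1$, for all three choices of $\F$ and all $p\le k+1$. This settles the case $p\le k+1$, $q\ge q_1$.

Suppose that $p>k+1$ and $q\ge q_1$. The Pfaffian, if present, has degree greater than~$j$. So modulo decomposable invariants, $Q$ is a nonzero multiple of the $j$th power sum of the eigenvalues. Hence its restriction to the Lie algebra of the corresponding group for $p=k+1$ is again indecomposable. The form $\omega_Q$ restricts on $X_{k+1,q}\subset X_{p,q}$ to the form given by this restricted polynomial. By the observation above, $\omega_Q$ does not have the Bellows property.

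Only finitely many pairs $p\le q<q_1$ remain, and we put these spaces in the list.

\smallskip
\textsl{Case 3: the spaces $Sp(2n,\R)/U(n)$ and $SO^*(2n)/U(n)$.}
Let $E$ be the homogeneous vector bundle given by the standard representation of~$U(n)$. The algebra $\CA^*(X)$ is generated by the Chern character forms $\ch_l(E)$. On the compact dual, $E\oplus E^*$ is trivial, so these forms vanish for even $l>0$. Thus an indecomposable $k$-form $\omega$ exists only when $j$ is odd, and then $\omega$ is the sum of $c\ch_j(E)$, with $c\ne0$, and a decomposable form.

Let $m=q_1$ and $n\ge2m$. The standard inclusions of $U(m,m)$ in $Sp(2n,\R)$ and in $SO^*(2n)$ give a totally geodesic subspace $X_{m,m}(\C)\subset X$. On it, $E$ is the sum of $E_+\oplus E_-^*$ and a trivial bundle, where $E_+$ is the tautological positive bundle and $E_-$ is its orthogonal complement. On the compact dual, $E_+\oplus E_-$ is trivial, so $\ch_j(E_-)=-\ch_j(E_+)$. Since $j$ is odd, $\ch_j(E)$ restricts to $2\ch_j(E_+)$.

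This is the form $\omega_Q$ for an indecomposable~$Q$, because $m\ge j$. As in Case~2, some flexion in $X_{m,m}(\C)$ changes its $\omega_Q$-volume. The decomposable part of $\omega$ contributes a constant by Theorem~\ref{t_even}(1). So $\omega$ does not have the Bellows property. We put the finitely many spaces with $n<2m$ in the list.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c_list}]
For each space in the first sentence of the corollary, $\CA^*(X)$ is generated by forms of odd degrees and of degree~$2$. By the K\"unneth formula, the same holds for products of such spaces. So every invariant form of even degree at least~$4$ is decomposable, and Theorems~\ref{t_odd} and~\ref{t_even}(1) apply.

The quaternionic hyperbolic space is $X_{1,q}(\HH)$. Its invariant $4$-form is a multiple of $\omega_Q$, where $Q(\xi)=|\xi|^2$ is the indecomposable quadratic invariant of~$Sp(1)$. For large~$q$, it does not have the Bellows property by Proposition~\ref{p_ex}. Its higher powers are decomposable.
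\end{proof}

\end{document}
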